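# Complete spectrum and separated bases for all irreducible rational gl(n) spin chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Maillet and Niccoli constructed separated bases and characterized the spectrum of twisted higher-spin $\mathfrak{gl}_2$ chains with generic inhomogeneities. We treat every rank and arbitrary finite-dimensional irreducible representations at the sites, with no genericity assumption. The only hypothesis is that the chain is irreducible over the Yangian, which holds for every homogeneous chain. For every regular twist, the algebra of transfer matrices is an explicit complete intersection, it generates a basis with factorized wave functions, and its joint eigenspaces are lines. We also treat periodic and degenerate twists. This proves Lu's perfect integrability conjectures for these chains.

## 1. Setting

Fix $n\ge2$, partitions $\lambda^{(1)},\dots,\lambda^{(N)}$ with at most $n$ rows, and $\theta_1,\dots,\theta_N\in\mathbb C$. On the $\mathfrak{gl}_n$-module $V=\bigotimes_aV_{\lambda^{(a)}}$ put
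$$L^{(a)}_{ij}(u)=(u-\theta_a)\delta_{ij}+E^{(a)}_{ij},\qquad T(u)=L^{(1)}(u)\cdots L^{(N)}(u),\qquad E_{ij}=\sum_aE_{ij}^{(a)}.$$
The quantum minor with rows $J=\{j_1<\dots<j_k\}$ and columns $I=\{i_1<\dots<i_k\}$ is
$$T_{J,I}(u)=\sum_{\pi\in S_k}\operatorname{sgn}(\pi)\,T_{j_{\pi(1)}i_1}(u)\cdots T_{j_{\pi(k)}i_k}(u-k+1).$$
For a twist $K\in GL_n$ with minors $K_{I,J}$, the transfer matrices are
$$\tau_k(u)=\sum_{|I|=|J|=k}K_{I,J}\,T_{J,I}(u),\qquad 0\le k\le n.$$
Their coefficients generate a commutative algebra $B_K\subset\operatorname{End}V$. Conjugating $K$ conjugates all $\tau_k$ by an element of $GL_n$ acting on $V$. We have $\tau_n=\det K\cdot\Delta$, where
$$\Delta(u)=\prod_a\prod_{x\in A_a}(u-x),\qquad A_a=\{\theta_a-\lambda_i^{(a)}+i-1:\ 1\le i\le n\}.$$
See [M2] for these standard facts.

Each coset $\Omega\in\mathbb C/\mathbb Z$ has a natural order, and intervals $[l,r]$, $(l,r)$ are taken inside a coset. Let $N_\Omega=\#\{a:A_a\subset\Omega\}$. Two sets $A,B$ are *chord separated* if no four points $x_1<x_2<x_3<x_4$ of one coset lie alternately in $A\setminus B$ and $B\setminus A$. By theorems of Molev and Nazarov–Tarasov [M1, Theorems 1.1 and 1.2]:

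> $V$ is irreducible over the Yangian $Y(\mathfrak{gl}_n)$ if and only if $A_1,\dots,A_N$ are pairwise chord separated.

Call the chain *uniform* if $A_a=A_b$ whenever $\theta_a-\theta_b\in\mathbb Z$. Uniform chains are irreducible. They include all homogeneous chains, and all chains whose $\theta_a$ are distinct modulo $\mathbb Z$.

A matrix is *regular* if it has one Jordan block for each eigenvalue. A finite-dimensional module over a commutative algebra is *perfect* if each generalized joint eigenspace is cyclic and contains exactly one eigenline. Equivalently, the module is cyclic and the image of the algebra is Frobenius. This is "perfect integrability" in [Lu].

### The spectral equations

A *candidate* is a tuple of scalar polynomials with
$$t_0=1,\qquad t_n=\det K\cdot\Delta,\qquad t_k=\operatorname{tr}(\Lambda^kK)\,u^{kN}+\text{lower terms}.$$
It has $N\binom n2$ free coefficients. Put $c_d=(-1)^dt_{n-d}/\det K$, so that $c_0=\Delta$.

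On each coset define an upper triangular matrix $D$ by $D_{x,x+d}=c_d(x+\varepsilon)$ for $0\le d\le n$, with all other entries zero. For $l<r$ and $X\subset(l,r)$ put
$$g^X_{lr}(\varepsilon)=\sum_{\substack{l=x_0<\dots<x_s=r\\ x_i\notin X}}(-1)^s\frac{D_{x_0x_1}\cdots D_{x_{s-1}x_s}}{D_{x_0x_0}\cdots D_{x_sx_s}} .$$
This is the $(l,r)$ entry of the inverse of $D$ after the rows and columns in $X$ are deleted.

Read $[l,r]$ from left to right. Write $+$ at points of $A\setminus X$, write $-$ at points of $X\setminus A$, and skip all other points. Let $\nu_A(l,r;X)$ be the number of maximal runs of $+$ signs in the resulting word, and put $\nu=\sum_a\nu_{A_a}$. The spectral equations are
$$g^X_{lr}=O\big(\varepsilon^{-\nu(l,r;X)}\big)\quad\text{as }\varepsilon\to0,\quad\text{for all }l<r\text{ and }X\subset(l,r).\tag{E}$$
They state that certain Laurent coefficients vanish, and these coefficients are polynomials in the coefficients of the candidate. For $n=2$ and $\theta_a$ distinct modulo $\mathbb Z$, they reduce to the tridiagonal determinant equations of [MN].

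## 2. Previous and new results

The strongest previous results that I know are the following.

- Maillet and Niccoli [MN] obtain separated bases and the complete spectrum for $n=2$ and generic inhomogeneities.
- Ryan and Volin [RV] construct separated bases for all $n$ and all $\lambda^{(a)}$, assuming that the $\theta_a$ are distinct modulo $\mathbb Z$. They note that their argument does not show that every solution of the Bethe equations labels a state.
- Ilin, Mashanova-Golikova and Rybnikov [IMR] prove cyclicity for regular diagonal twists and their limits, on tensor products of skew modules with generic parameters. They conjecture it for all tame modules.
- Mukhin–Tarasov–Varchenko [MTV2] and Chernyak–Leurent–Volin [CLV] prove completeness and perfect integrability for non-generic inhomogeneities when every site carries the vector representation.
- For $n=2$, Tarasov [T] proves completeness for the periodic chain with arbitrary spins. Mashanova-Golikova [MG] proves cyclicity for regular twists under a separation condition on the inhomogeneities.
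- For $N=1$, and for Gaudin models, the corresponding results are due to Feigin–Frenkel–Rybnikov [FFR], Rybnikov [R] and Lu [Lu].

Lu [Lu, Conjectures 1.1 and 1.2] conjectured that every finite-dimensional irreducible Yangian module is perfect for a regular diagonal twist, and that its space of singular vectors is perfect for $K=1$.

**Theorem 1.** *Let $V$ be irreducible and let $K\in GL_n$.*

**(a)** *A candidate is a joint eigenvalue of the $\tau_k$ if and only if it satisfies (E). The ideal of these equations is generated by $N\binom n2$ of them, and the quotient algebra $R_K$ has dimension $\dim V$.*

**(b)** *If $K$ is regular, then $B_K\cong R_K$ and $V$ is perfect. In particular, every joint eigenspace is a line.*

**(c)** *For each $1\le k<n$ fix $kN$ distinct points $w_{kj}$. There is a set $\mathcal H$ of exponent vectors, independent of $K$, with the following property. For every regular $K$ there is a covector $\xi$ such that*
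$$\langle\alpha|=\xi\prod_{k,j}\tau_k(w_{kj})^{\alpha_{kj}},\qquad\alpha\in\mathcal H,$$
*is a basis of $V^*$. The eigenvector with eigenvalue $t$ can be normalized so that*
$$\langle\alpha|t\rangle=\prod_{k,j}t_k(w_{kj})^{\alpha_{kj}}.$$
*If $K^{-1}$ is a companion matrix with ones on the superdiagonal, one can take for $\xi$ the coordinate of the lowest weight vector.*

**(d)** *If $K$ is diagonal, with centralizer $\mathfrak l\subset\mathfrak{gl}_n$, then the space of $\mathfrak l$-singular vectors of $V$ is perfect. This includes $K=1$.*

**Theorem 2 (quantum spectral curve).** *Let the chain be uniform, let $K\in GL_n$, and put $\phi(u)=\prod_a(u-\theta_a)$. A candidate is a joint eigenvalue if and only if*
$$\sum_{k=0}^n(-1)^k\,t_k(u)\Big(\prod_{i=k}^{n-1}\phi(u-i)\Big)Q(u-k)=0\tag{TQ}$$
*has $n$ linearly independent solutions of the form $\kappa^uq(u)$ with $q$ a polynomial. (One logarithm is fixed for each $\kappa\ne0$.)*

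**Theorem 3.** *Every finite-dimensional irreducible tame $Y(\mathfrak{gl}_n)$-module is perfect for every regular $K\in GL_n$.*

Theorem 1 proves both of Lu's conjectures for all irreducible tensor products of evaluation modules. For $n=2$ these are all the finite-dimensional irreducible modules, up to a scalar factor in $T(u)$. In Theorem 2 the new part is the "if" direction; for the other direction compare [MTV1]. Theorem 3 proves the conjecture of [IMR] for all regular twists.

I do not treat all irreducible Yangian modules for $n\ge3$, or the limit subalgebras of [IMR]. Diagonalizability is not claimed, since it fails for some twists. The basis in (c) is separated in the sense of [MN]: it is generated by transfer matrices and it factorizes the wave functions. The set $\mathcal H$ is given by any monomial basis of an explicit graded algebra.

The degeneration to a nilpotent matrix and the socle argument in §5 are adapted from [FFR]. The passage to non-regular twists follows an idea of [R]. The main new step is §4, which finds the right equations when inhomogeneities collide.

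## 3. The transfer matrices satisfy (E)

In this section $V$ need not be irreducible. The $c_d$ may have coefficients in any commutative $\mathbb C$-algebra, always with $c_0=\Delta$. We write $\nu_A(X)$ when $l,r$ are understood, and $X+x$ for $X\cup\{x\}$.

**Lemma 1.** *Let $x\in(l,r)\setminus X$, $X'=X\cap(l,x)$ and $X''=X\cap(x,r)$. If (E) holds for $(l,x,X')$ and $(x,r,X'')$, then*
$$g_{lr}^X-g_{lr}^{X+x}=O(\varepsilon^{-\mu}),\qquad \mu=\sum_a\max\{\nu_{A_a}(X),\nu_{A_a}(X+x)\}.$$

*Proof.* The difference is the sum over paths through $x$, which equals $g_{lx}^{X'}D_{xx}\,g_{xr}^{X''}$. The factor $D_{xx}$ vanishes to order $\#\{a:x\in A_a\}$. Finally,
$$\nu_A(l,x;X')+\nu_A(x,r;X'')-\mathbf 1_{x\in A}$$
equals $\nu_A(X)$ if $x\in A$, and equals $\nu_A(X+x)$ if $x\notin A$. ∎

**Lemma 2.** *Let the chain be uniform and fix a coset $\Omega$. Suppose that whenever $l$ is far enough left and $r$ is far enough right, there is a matrix $(y_j(x))$ of power series in $\varepsilon$, with $n$ columns and with rows $x\in[l,r+n]$, such that:*

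1. *$\sum_dc_d(x+\varepsilon)\,y_j(x+d)=0$ for $x\in[l,r]$;*
2. *the first $n$ rows form an invertible matrix;*
3. *the last $n$ rows are divisible by $\varepsilon^{N_\Omega}$.*

*Then (E) holds on $\Omega$.*

*Proof.* We may assume $N_\Omega>0$. Let $A$ be the common value of the sets $A_a\subset\Omega$. Take a large interval $W=[l,r]\supset A$, and let $D_W$ be the $W\times W$ block of $D$.

Let $U$ be the $W\times W$ identity matrix with its first $n$ columns replaced by the $y_j$. It is invertible by condition 2. By conditions 1 and 3,
$$D_WU=D'\operatorname{diag}(\varepsilon^{N_\Omega}I_n,\,I)$$
for a matrix $D'$ of power series. Since $\det D_W$ is $\varepsilon^{nN_\Omega}$ times a unit, $D'$ is invertible. So $D_W^{-1}=O(\varepsilon^{-N_\Omega})$. As $W$ is arbitrarily large, $g^\varnothing_{lr}=O(\varepsilon^{-N_\Omega})$ for all $l<r$.

Now prove (E) by induction on $r-l$. If $\nu_A(X)=0$, all denominators in $g^X_{lr}$ are units. Otherwise build $X$ from $\varnothing$ one point at a time, adding $X\cap A$ first and $X\setminus A$ afterwards. During the first stage $\nu_A\le1$. During the second stage $\nu_A$ does not decrease. So it never exceeds $\nu_A(X)$, and Lemma 1 gives the bound. ∎

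To produce the solutions $y_j$ we use symmetric fusion. With $m$ auxiliary copies of $\mathbb C^n$, the product $T_1(u)\cdots T_m(u-m+1)$ preserves $S^m\mathbb C^n\otimes V$. Put
$$h_m(u)=\operatorname{tr}_{S^m\mathbb C^n}\,K^{\otimes m}\,T_1(u)\cdots T_m(u-m+1),$$
with $h_0=1$ and $h_m=0$ for $m<0$. The MacMahon theorem [MR] for the Manin matrix $KT(u)e^{-\partial_u}$ gives the standard fusion relation
$$\sum_{k=0}^n(-1)^k\tau_k(u)\,h_{m-k}(u-k)=\delta_{m0}.\tag{1}$$
In particular $h_m(u)\in B_K[u]$. Write $u^{\underline m}=u(u-1)\cdots(u-m+1)$ and $p_a=|\lambda^{(a)}|$.

**Lemma 3.** *For all sufficiently large $m$,*
$$h_m(u)=\prod_a(u-\theta_a)^{\underline{m-p_a}}\ \sum_{\kappa\in\operatorname{Spec}K}\kappa^m\,q_\kappa(m,u-m),$$
*where the $q_\kappa$ are fixed $\operatorname{End}V$-valued polynomials in two variables.*

*Proof.* The fused product factors over the sites. Consider one site, with $\theta=0$, and cut $V_\lambda$ out of $(\mathbb C^n)^{\otimes p}$ by a Young symmetrizer. After transposing the auxiliary spaces, $L_i(u)$ becomes $u+\sum_{s=1}^p\sigma_{is}$, where $\sigma_{is}$ exchanges auxiliary factor $i$ and quantum factor $s$.

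Let $H$ be the auxiliary symmetrizer. We have the Capelli-type identity (compare [O])
$$H\prod_{i=1}^m\Big(u-i+1+\sum_s\sigma_{is}\Big)=\sum_ju^{\underline{m-j}}\,H\Theta_j,\qquad \Theta_j=\sum_{|J|=j}\sum_{\psi}\prod_{i\in J}\sigma_{i,\psi(i)}.$$
Here $J\subset\{1,\dots,m\}$, and $\psi$ runs over injections $J\to\{1,\dots,p\}$.

To prove it by induction, multiply on the right by the factor $i=m+1$. If $s=\psi(i)$ is already used, then $\sigma_{is}\sigma_{m+1,s}$ equals an auxiliary transposition times $\sigma_{is}$, and $H$ absorbs the transposition. These terms and the scalar term give the factor $u-m+j$. An unused $s$ extends $\psi$ to $J\cup\{m+1\}$.

Only $j\le p$ occurs, and $u^{\underline{m-j}}=u^{\underline{m-p}}(u-m+p)^{\underline{p-j}}$. Each $\Theta_j$ commutes with the Young symmetrizer. On $S^m\mathbb C^n$, viewed as polynomials of degree $m$ in $z_1,\dots,z_n$, it acts as a combination of the operators $z_{a_1}\cdots z_{a_j}\partial_{b_1}\cdots\partial_{b_j}$ with coefficients in $\operatorname{End}V_\lambda$ independent of $m$. These operators come from $U(\mathfrak{gl}_n)$. Hence
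$$h_m(u)=\prod_a(u-\theta_a)^{\underline{m-p_a}}\,\operatorname{tr}_{S^m\mathbb C^n}\big(K\,\Psi(u-m)\big)$$
for a fixed polynomial $\Psi$ with coefficients in $U(\mathfrak{gl}_n)\otimes\operatorname{End}V$.

For $Z\in U(\mathfrak{gl}_n)$, the series $\sum_ms^m\operatorname{tr}_{S^m\mathbb C^n}(KZ)$ is obtained by differentiating $\det(1-sK)^{-1}$ in $K$. So it is rational in $s$, with poles only at the points $\kappa^{-1}$. Partial fractions give the claim. ∎

Let $\Sigma I$ denote the sum of the elements of $I$. For an arbitrary $n\times n$ matrix $C$ define
$$c_d(u;C)=(-1)^d\sum_{|I|=|J|=d}(-1)^{\Sigma I+\Sigma J}\,C_{J,I}\,T_{J^c,I^c}(u).\tag{2}$$
Jacobi's formula for complementary minors gives $c_d(u;K^{-1})=(-1)^d\tau_{n-d}(u)/\det K$. By continuity, commutativity and covariance under conjugation hold for every $C$. The coefficient of $u^{(n-d)N}$ in (2) is $\gamma_d(C)=(-1)^d\operatorname{tr}\Lambda^dC$.

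**Proposition 4.** *For all $\theta$ and all $C$, the operators $c_d(u;C)$ satisfy (E).*

*Proof.* The equations are polynomial in $C$, so we may assume $C=K^{-1}$.

First let the $\theta_a$ be distinct modulo $\mathbb Z$. Apply Lemma 2 with
$$y_j(x)=h_{x-j}(x+\varepsilon-n),\qquad j\in[l,l+n-1].$$
Condition 1 follows from (1), and the first $n$ rows are unitriangular. The falling factorial for site $a$ in Lemma 3 runs from $\varepsilon+x-n-\theta_a$ down to $\varepsilon+j+p_a-n-\theta_a+1$. If $\theta_a\in\Omega$, $l$ is far left and $x>r$ is far right, it contains the factor $\varepsilon$. This gives condition 3.

For arbitrary $\theta$, fix $l,r,X$ and replace each $\theta_a$ by $\theta_a+\eta_a$. The expression
$$F=g^X_{lr}\prod_{x\in[l,r]}D_{xx}$$
is a polynomial in $(\varepsilon,\eta)$. Put $b_a=|A_a\cap[l,r]|$, using the unperturbed sets.

Suppose $b_a>0$. For generic $\eta$, the first case, applied to the coset shifted by $\eta_a$, shows that $F$ vanishes at $\varepsilon=\eta_a$ to order at least $b_a-\nu_{A_a}(X)$. The linear forms $\varepsilon-\eta_a$ are pairwise coprime. So $F$ is divisible by $\prod_a(\varepsilon-\eta_a)^{b_a-\nu_{A_a}(X)}$. At $\eta=0$ the product $\prod_xD_{xx}$ vanishes to order exactly $\sum_ab_a$, and (E) follows. ∎

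## 4. A complete intersection

From now on $V$ is irreducible. For each coset with $N_\Omega>0$, fix a finite interval $W\subset\Omega$ containing all the sets $A_a\subset\Omega$. Put $\Phi_d(m)=\sum_{i\le d}\binom mi$. We use Galashin's purity theorem [G, Theorem 1.2]:

> Every inclusion-maximal family of pairwise chord separated subsets of $\{1,\dots,m\}$ has $\Phi_3(m)$ members.

Extend the family of sets $A_a\subset\Omega$ to such a maximal family $\mathcal M$ of subsets of $W$. For $l<r$ in $W$, put $\mathcal M_{lr}=\{M\cap[l,r]:M\in\mathcal M\}$. This family is again chord separated. Define
$$\mathcal X_{lr}=\{X\subset(l,r):\ X,\ X+l,\ X+r,\ X+l+r\in\mathcal M_{lr}\}.$$

**Lemma 5.**

1. *$\mathcal X_{lr}$ is a chain $\varnothing=X_0\subset X_1\subset\dots\subset X_q=(l,r)$ with $|X_k|=k$.*
2. *If $X_{k+1}=X_k+x$, then $X_k\cap(l,x)\in\mathcal X_{lx}$ and $X_k\cap(x,r)\in\mathcal X_{xr}$.*
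3. *Let $A\in\mathcal M$. If $l,r\in A$, then $\nu_A(X_k)$ is $1$ when $X_k\subset A$ and $2$ otherwise. If $\{l,r\}\not\subset A$, then $\nu_A(X_k)$ is non-increasing in $k$.*

*Proof.* (1) We use a standard counting argument for set systems. A family *shatters* $S$ if its members cut out every subset of $S$. By the Sauer–Shelah lemma, a family on $m$ points that shatters no $(d+1)$-set has at most $\Phi_d(m)$ members. Call such a family *$d$-maximum* if equality holds.

Let $\mathcal F$ be $d$-maximum and let $e$ be a point. On the remaining points form
$$\mathcal F'=\{F\setminus\{e\}:F\in\mathcal F\},\qquad \mathcal F''=\{F\not\ni e:\ F,\,F+e\in\mathcal F\}.$$
The first family shatters no $(d+1)$-set, and the second shatters no $d$-set. Also $|\mathcal F|=|\mathcal F'|+|\mathcal F''|$ and $\Phi_d(m)=\Phi_d(m-1)+\Phi_{d-1}(m-1)$. So $\mathcal F'$ is $d$-maximum and $\mathcal F''$ is $(d-1)$-maximum.

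A chord separated family shatters no 4-set, so $\mathcal M$ is 3-maximum. Therefore $\mathcal M_{lr}$ is 3-maximum and $\mathcal X_{lr}$ is 1-maximum. Thus $\mathcal X_{lr}$ has $1+|(l,r)|$ members.

Suppose $X,X'\in\mathcal X_{lr}$ are incomparable, say $i\in X\setminus X'$, $j\in X'\setminus X$ and $i<j$. Then $X'+l$ and $X+r$ alternate on $l<i<j<r$, which is impossible. So $\mathcal X_{lr}$ is a chain, and its size makes it a maximal chain.

(2) All eight sets $X_k\cup S$ with $S\subset\{l,x,r\}$ belong to $\mathcal M_{lr}$. Restrict them to $[l,x]$ and to $[x,r]$.

(3) Let $X\in\mathcal X_{lr}$. Chord separation of $A\cap[l,r]$ and $X$ gives $\nu_A(X)\le2$. This proves the first assertion.

If $\nu_A(X)=2$, there are $i<j<k$ in $[l,r]$ with signs $+,-,+$. If also $r\notin A$, then $A$ and $X+r$ alternate on $i<j<k<r$. So $r\in A$, and likewise $l\in A$. Hence, when $\{l,r\}\not\subset A$, the value $\nu_A(X)$ is $0$ if $A\cap[l,r]\subset X$ and $1$ otherwise. ∎

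**The selected equations.** Fix $l<r$ in $W$. Let $e_k$ be the number of sites $a$ such that $l,r\in A_a$ and $X_k$ is the largest member of $\mathcal X_{lr}$ contained in $A_a$. From (E) we select the following equations:
$$\text{the coefficient of }\varepsilon^{-\nu(X_k)-j}\text{ in }g_{lr}^{X_k}\text{ is zero},\qquad 0\le k\le q,\quad1\le j\le e_k.\tag{S}$$
There is one equation for each site $a$ and each pair $l<r$ in $A_a$. So there are $N\binom n2$ equations in total.

**Lemma 6.** *The equations (S) imply (E) for all $l<r$ in $W$ and all $X\in\mathcal X_{lr}$. In particular, they imply $D_W^{-1}=O(\varepsilon^{-N_\Omega})$.*

*Proof.* Use induction on $r-l$, and for fixed $l,r$ use descending induction on $k$. It suffices to show that
$$g_{lr}^{X_k}=O(\varepsilon^{-\nu(X_k)-e_k}),\tag{3}$$
because (S) then removes the $e_k$ extra orders.

For $k=q$ we have $g_{lr}^{X_q}=-D_{lr}/(D_{ll}D_{rr})$. Its pole has order at most $\sum_a|A_a\cap\{l,r\}|$, which equals $\nu(X_q)+e_q$.

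For $k<q$, Lemma 5(2) and the induction hypothesis allow us to apply Lemma 1 to $g_{lr}^{X_k}-g_{lr}^{X_{k+1}}$. By Lemma 5(3), the exponent $\mu$ there equals $\nu(X_k)+e_k$. Since $\mu\ge\nu(X_{k+1})$, we get (3).

For the last assertion, note that $\nu(l,r;\varnothing)\le N_\Omega$ and that each $D_{xx}$ vanishes to order at most $N_\Omega$. ∎

**Lemma 7.** *Let $c_0=\Delta$, let $c_n=0$, and let $c_1,\dots,c_{n-1}$ be scalar polynomials with $\deg c_d<(n-d)N$. If (S) holds, then $c_1=\dots=c_{n-1}=0$.*

*Proof.* Suppose not, and let $d\ge1$ be maximal with $c_d\ne0$. Delete the first $d$ columns and the last $d$ rows of $D_W$. The result is lower triangular, with diagonal entries $c_d(x+\varepsilon)$ at distinct points $x\in W$.

By Jacobi's formula, its determinant is $\pm\det D_W$ times a $d\times d$ minor of $D_W^{-1}$. By Lemma 6, it vanishes at $\varepsilon=0$ to order at least $nN_\Omega-dN_\Omega$. So $c_d$ has at least $(n-d)N_\Omega$ zeros in $\Omega$, counted with multiplicity. Summing over the cosets gives at least $(n-d)N$ zeros, a contradiction. ∎

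Let $P$ be the polynomial ring in variables $z_{dj}$, for $1\le d<n$ and $1\le j\le(n-d)N$, graded by $\deg z_{dj}=d$. There are $N\binom n2$ variables.

For $\gamma\in\mathbb C^n$, put $c_0=\Delta$ and $c_n=\gamma_n$. For $1\le d<n$, define $c_d\in P[u]$ by interpolation:
$$c_d(u)=\gamma_du^{(n-d)N}+\text{lower terms},\qquad c_d(w_{n-d,j})=z_{dj}.$$
Let $R(\gamma)$ be the quotient of $P$ by the equations (S). If $\gamma_d$ is also given degree $d$, every Laurent coefficient of $g^X_{lr}$ is homogeneous of degree $r-l$.

By Lemma 7, the homogeneous equations defining $R(0)$ have only the zero solution. Their number equals the number of variables, so they form a regular sequence. The Hilbert series of $R(0)$ is therefore
$$\prod_a\prod_{i<j}\frac{1-s^{\lambda_i^{(a)}-\lambda_j^{(a)}+j-i}}{1-s^{\,j-i}}.$$
Weyl's dimension formula gives
$$\dim R(0)=\dim V.\tag{4}$$
As a complete intersection, $R(0)$ is Gorenstein. Its socle is its one-dimensional top component, which has degree
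$$\delta=\sum_a\sum_{i<j}\big(\lambda^{(a)}_i-\lambda^{(a)}_j\big).$$

## 5. Proof of Theorem 1

Let $v$ be the tensor product of the highest weight vectors. Grade $V$ by *depth*, meaning the eigenvalue of $\sum_iiE_{ii}$ minus its value on $v$. The largest depth is $\delta$, and it is attained only on the lowest weight line. Let $\xi$ be the coordinate of that line.

The term $T_{J^c,I^c}$ in (2) changes depth by $\Sigma I-\Sigma J$. By Proposition 4, each matrix $C$ makes $V$ a module over $R(\gamma(C))$, and hence over $P$. We denote this module by $V^C$.

### The nilpotent case

Let $C_0$ have ones on the superdiagonal and zeros elsewhere. Then $\gamma(C_0)=0$, and $c_d(u;C_0)$ raises depth by exactly $d$. Moreover,
$$c_1(u;C_0)=\sum_jT_{\{j\}^c,\{j+1\}^c}(u)=u^{(n-1)N-1}f+\text{lower terms},\qquad f=\sum_jE_{j+1,j}.$$
So an element of degree one in $R(0)$ acts as $f$.

For the principal $\mathfrak{sl}_2$, the vector $v$ is a highest weight vector of weight $\delta$. Hence $f^\delta v\ne0$, and the socle of $R(0)$ does not annihilate $v$. Every nonzero ideal of $R(0)$ contains the socle. So the map
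$$R(0)\to V^{C_0},\qquad b\mapsto bv,$$
is injective. By (4) it is bijective.

### Regular matrices

Call $C$ *Hessenberg* if $C_{i,i+1}=1$ for all $i$ and $C_{ij}=0$ for $j>i+1$. Every regular matrix is conjugate to a companion matrix of this form. For Hessenberg $C$, formula (2) shows that $c_d(u;C)-c_d(u;C_0)$ is a sum of terms that raise depth by less than $d$.

Choose a monomial basis $\{z^\alpha:\alpha\in\mathcal H\}$ of $R(0)$. The vector $z^\alpha v$ computed in $V^C$ equals the one computed in $V^{C_0}$ plus terms of smaller depth. So these vectors form a basis of $V^C$.

The same monomials span $R(\gamma)$, because the top-degree parts of its defining equations are those of $R(0)$. Therefore
$$R(\gamma(C))\to V^C,\qquad b\mapsto bv,$$
is an isomorphism.

All the equations (E) annihilate $V^C$, so they lie in the ideal generated by (S). Thus $R_K=R(\gamma(K^{-1}))$, and this algebra has dimension $\dim V$. The algebra $R(\gamma(C))$ is a zero-dimensional complete intersection, so each of its local factors has a one-dimensional socle. We conclude:
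$$V^C\text{ is perfect for every regular matrix }C,\text{ invertible or not.}\tag{5}$$
This proves (b), and it proves (a) for regular $K$.

For (c), take $C=K^{-1}$ Hessenberg and consider the matrix $\xi(z^\alpha z^\beta v)$, with $\alpha,\beta\in\mathcal H$. Its entries vanish when $\deg z^\alpha+\deg z^\beta<\delta$. When the sum equals $\delta$, they agree with the nondegenerate socle pairing of $R(0)$. So the matrix is invertible, and the covectors $\xi z^\alpha$ form a basis.

Each $z_{dj}$ acts as a nonzero multiple of $\tau_{n-d}(w_{n-d,j})$. After relabelling by $k=n-d$ and rescaling, these covectors are the $\langle\alpha|$. An eigenvector killed by $\xi$ would be killed by the whole basis. So we can normalize $\xi|t\rangle=1$, which gives the product formula.

### Arbitrary twists

Let $C$ be upper triangular with diagonal part $C_s$. By (2), the subspaces of depth at least $j$ are submodules of $V^C$, and the associated graded module is $V^{C_s}$. So the joint eigenvalues depend only on $C_s$. Comparing with the Hessenberg matrix $C_s+C_0$ proves (a) for every $K$.

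For (d) we use the following observation. A subscript $\chi$ denotes a generalized joint eigenspace.

**Lemma 8.** *Let $V'$ be a perfect $P$-module with a finite filtration by submodules. Suppose that the first and last nonzero modules among the $(\operatorname{gr}_jV')_\chi$ are both isomorphic to $Z$. Then $Z$ is perfect.*

*Proof.* Taking generalized eigenspaces is exact. So $Z$ is both a quotient and a submodule of $V'_\chi$. As a quotient it is cyclic, and as a submodule it has only one eigenline. ∎

Let $K=\operatorname{diag}(k_1,\dots,k_n)$, with equal entries adjacent. The algebra $B_K$ commutes with $\mathfrak l$. We check that it contains the image of the centre of $U(\mathfrak l)$.

Write $u^{-N}T(u)=1+u^{-1}\mathcal E+\cdots$, where $\mathcal E_{ij}=E_{ij}-\delta_{ij}\sum_a\theta_a$. Expanding the column determinant gives
$$\operatorname{cdet}\big(1-u^{-N}T(u)Ke^{-\partial_u}\big)=\sum_k(-1)^k\,(u^{\underline k})^{-N}\,\tau_k(u)\,e^{-k\partial_u}.$$
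Let $\kappa$ be an eigenvalue of $K$ of multiplicity $m$. Apply both sides to $\kappa^uu^z$ and expand at $u=\infty$.

On a series with leading term $\kappa^uu^{z'}$, an entry in a column with $k_j\ne\kappa$ multiplies the leading coefficient by $(1-k_j/\kappa)\delta_{ij}$. An entry in a column with $k_j=\kappa$ lowers the exponent by one and multiplies the leading coefficient by $z'\delta_{ij}-\mathcal E_{ij}$. So the coefficient of $\kappa^uu^{z-m}$ is a nonzero scalar times
$$\operatorname{cdet}\big[(z-m+j)\delta_{ij}-\mathcal E_{ij}\big]_{i,j=1}^m,$$
where the indices are numbered within the $\kappa$-block. This is the Capelli determinant, whose coefficients generate the centre of $U(\mathfrak{gl}_m)$. The right side of the identity shows that these coefficients lie in $B_K$.

It follows that each generalized eigenspace of $B_K$ is $\mathfrak l$-isotypic. So it has the form $U\otimes Z$, where $U$ is an irreducible $\mathfrak l$-module and $P$ acts on $Z$. Its components of least and greatest depth come from the highest and lowest weight lines of $U$, so both are isomorphic to $Z$.

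Apply Lemma 8 to the depth filtration of $V^{K^{-1}+C_0}$, which is perfect by (5). It shows that $Z$ is perfect. The space of $\mathfrak l$-singular vectors is the direct sum of these modules $Z$, one for each joint eigenvalue. This proves (d). ∎

## 6. Proof of Theorem 2

Put $G(u)=\prod_a\Gamma(u-\theta_a+1)$. A function $Q$ solves (TQ) exactly when $y=GQ$ solves
$$\sum_k(-1)^kt_k(u)\,y(u-k)=0.\tag{6}$$
Fix $w$ not congruent to any $\theta_a$ modulo $\mathbb Z$. On $w+\mathbb Z$, the first and last coefficients of (6) and of (TQ) do not vanish.

Suppose that $t$ is an eigenvalue. For $u\in w+\mathbb Z$ and $0\le j<n$, let $y_j(u)$ be the corresponding eigenvalue of $h_{u-w-j}(u)$. By (1), these sequences solve (6) for $u\ge w+n$. Their initial values are unitriangular, so they are linearly independent on every right half-line.

By Lemma 3, for large $u$ each $y_j/G$ is a sum of terms $\kappa^uq(u)$ with distinct $\kappa$. Exponential sequences with distinct bases are linearly independent over the polynomials. So each term solves (TQ) identically, and these terms include $n$ independent solutions.

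Conversely, let $Q_1,\dots,Q_n$ be independent solutions of the stated form. Their restrictions to $w+\mathbb Z$ are independent solutions of a nondegenerate recurrence of order $n$. So $\det[Q_j(u+i)]_{i,j=1}^n$ is not identically zero. It is an exponential times a polynomial, so it has finitely many zeros.

On a coset $\Omega$ put
$$y_j(x)=\varepsilon^{N_\Omega}\,(GQ_j)(x+\varepsilon-n).$$
The factor $\varepsilon^{N_\Omega}G(x+\varepsilon-n)$ is a power series in $\varepsilon$. It is a unit for $x$ far left, and it is divisible by $\varepsilon^{N_\Omega}$ for $x$ far right. So the hypotheses of Lemma 2 hold, and $t$ satisfies (E). By Theorem 1(a), $t$ is an eigenvalue. ∎

## 7. Proof of Theorem 3

As in [IMR], we pass to a larger rank. We recall the needed facts from [NT] and [M2].

Let $M=\{1,\dots,m\}$, and restrict a $\mathfrak{gl}_{m+n}$-module to $\mathfrak{gl}_m$:
$$V_\lambda=\bigoplus_\mu V_\mu\otimes V_{\lambda/\mu}.$$
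For $I,J$ disjoint from $M$, the quantum minor $L_{M\cup J,M\cup I}(u)$ acts on each summand through the second factor. It acts as the scalar $\prod_{i\le m}(u-\theta+\mu_i-i+1)$ times the $(J,I)$ quantum minor, at $u-m$, of the skew $Y(\mathfrak{gl}_n)$-module $V_{\lambda/\mu}$.

Up to a scalar factor in $T(u)$, every irreducible tame module is a tensor product
$$Z_{\boldsymbol\mu}=\bigotimes_aV_{\lambda^{(a)}/\mu^{(a)}}$$
with the $\theta_a$ distinct modulo $\mathbb Z$. By adding empty rows, we may use the same $m\ge1$ at all sites.

Let $V=\bigotimes_aV_{\lambda^{(a)}}$ be the corresponding $\mathfrak{gl}_{m+n}$ chain. It is irreducible. Take $C=C_0\oplus K^{-1}$, with $C_0$ of size $m$. This matrix is regular, so $V^C$ is perfect by (5). Filter $V$ lexicographically by the eigenvalues of
$$\rho=\sum_{i\le m}iE_{ii},\qquad \zeta=\sum_{a<N}\sum_{b\le a}\sum_{i\le m}E_{ii}^{(b)}.$$

The terms of (2) that use an entry of $C_0$ strictly raise $\rho$. The other terms preserve $\rho$, and they involve only the minors
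$$T_{M\cup J,M\cup I}=\sum_{S_1,\dots,S_{N-1}}L^{(1)}_{M\cup J,S_1}L^{(2)}_{S_1,S_2}\cdots L^{(N)}_{S_{N-1},M\cup I}.$$
A term of this sum raises $\zeta$ by $\sum_a(m-|S_a\cap M|)\ge0$. So the filtration consists of submodules, and only the terms with all $S_a\supset M$ survive in the associated graded module
$$\operatorname{gr}V^C=\bigoplus_{\boldsymbol\mu}\Big(\bigotimes_aV_{\mu^{(a)}}\Big)\otimes Z_{\boldsymbol\mu}.$$

Put $\Delta_{\boldsymbol\mu}(u)=\prod_a\prod_{i\le m}(u-\theta_a+\mu_i^{(a)}-i+1)$. On the summand $\boldsymbol\mu$, the operator $c_d(u;C)$ acts as zero for $d>n$. For $d\le n$ it acts as $\Delta_{\boldsymbol\mu}(u)$ times the operator $c_d(u-m;K^{-1})$ of $Z_{\boldsymbol\mu}$.

In particular, $c_n$ acts as $(-1)^n\Delta_{\boldsymbol\mu}/\det K$. This polynomial determines $\boldsymbol\mu$, because the $\theta_a$ are distinct modulo $\mathbb Z$. So each joint eigenvalue $\chi$ occurs in only one summand.

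On that summand $\zeta$ is constant, and each extreme value of $\rho$ is attained on a single line of $\bigotimes_aV_{\mu^{(a)}}$. Lemma 8 shows that $(Z_{\boldsymbol\mu})_\chi$ is perfect for every $\chi$. Hence $Z_{\boldsymbol\mu}$ is perfect. ∎
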